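\documentclass[11pt]{amsart}
\usepackage{geometry, amssymb, amscd, hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\Sus}{\Sigma^{\infty}_{+}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\ur}{\underline{r}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
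\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{nn}[theorem]{}

\title[The $h$-cobordism theorem without stabilization]{The parametrized $h$-cobordism theorem\\ without stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Parametrized torsion describes the space of concordances of a smooth manifold only in a range
of degrees. We show that for manifolds of dimension at least $9$ the torsion and the Taylor
approximation of manifold calculus together describe this space in all degrees, and that the
only relation between them is given by the cyclotomic trace. In particular, the failure of manifold
calculus to converge for concordances depends only on the fundamental group, and is measured by
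the fiber of the cyclotomic trace of its group ring.
\end{abstract}

\maketitle

\section{Introduction}
\label{INTRO}

Whitehead torsion is a complete invariant of a high dimensional $h$-cobordism. Parametrized torsion
invariants were introduced by Waldhausen \cite{Wald}, Bismut and Lott \cite{BL}, Igusa and Klein \cite{Ig2},
and Dwyer, Weiss and Williams \cite{DWW} in order to play a similar role for bundles of manifolds.
Much is known about their formal properties. Additivity, for example, was established for the
topological torsion by Badzioch and Dorabia{\l}a \cite{BD}, and for the smooth torsion
in \cite{BDKW}, where it led to a comparison of two of the constructions.
This paper is concerned with a question which lies behind that work: how far is parametrized torsion
from being a complete invariant, and what has to be added to it?

The basic case is again that of $h$-cobordisms. Let $M$ be a compact smooth $d$-manifold. The loop space of the
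space of $h$-cobordisms on $M$ is the group $C(M)$ of concordances, that is, of diffeomorphisms of $M\times I$ fixed near
$M\times 0\cup\partial M\times I$. Let $\Wh(M)$ be the cofiber of the unit map $\Sus M\to A(M)$ to the $A$-theory spectrum. In its
universal form parametrized torsion is a map
$$\tau\colon C(M)\longrightarrow \Omega^{\infty+2}\Wh(M).$$
By the stable parametrized $h$-cobordism theorem \cite{WJR} it becomes an equivalence when
$C(M)$ is replaced by $\colim_q C(M\times I^{q})$. By a theorem of Igusa \cite{Ig1} the map $\tau$ itself is about
$d/3$-connected. It is not an equivalence: unstable classes appear near degree $d$,
already for discs and solid tori \cite{KRW}, \cite{FM}.

A second invariant of concordances comes from the manifold calculus of Weiss \cite{We2}. It records,
in a coherent way, what a concordance does to finite collections of vertical arcs in $M\times I$.

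\begin{definition}
\label{TAYLOR}
Let $\cD$ be the set of compact submanifolds $U\subset M$ which are disjoint unions of a collar of $\partial M$
and finitely many $d$-discs. We order it by writing $U<U'$ if $U$ lies in the interior of $U'$, and we let $M_{U}$ be the
closure of $M\setminus U$. Let $CE(U,M)$ be the space of embeddings $U\times I\to M\times I$ which
are fixed near $U\times 0\cup \partial M\times I$ and take $U\times 1$ to $M\times 1$.
The \emph{Taylor approximation} of $C(M)$ is the homotopy limit
$$\hC(M):=\lim_{U\in\cD}CE(U,M).$$
\end{definition}

Restriction gives a map $C(M)\to\hC(M)$. For concordance embeddings of codimension at least $3$ the analogous
map is an equivalence, by the disjunction theorem of Goodwillie \cite{Go1}. In codimension $0$ that theorem
gives no information. Our main result says that the two invariants complement each other exactly. Let $TC(M)$ be the integral
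topological cyclic homology of $\bS[\Omega M]$, and let $\Wh^{TC}(M)$ be the cofiber of the composite
$\Sus M\to A(M)\to TC(M)$ of the unit and the cyclotomic trace.

\begin{theorem}
\label{MAIN}
Let $M$ be a compact connected smooth manifold of dimension $d\geq 9$. There is a homotopy cartesian square
$$\begin{CD}
C(M) @>\tau>> \Omega^{\infty+2}\Wh(M)\\
@VVV @VVV\\
\hC(M) @>>> \Omega^{\infty+2}\Wh^{TC}(M)
\end{CD}$$
in which the right vertical map is induced by the cyclotomic trace.
\end{theorem}

The theorem is integral, it holds in all degrees, and it makes no assumption on the fundamental group or on the tangent bundle of $M$.
For a ring $R$ let $\Kinv(R)$ be the fiber of the cyclotomic trace $K(R)\to TC(R)$.

\begin{corollary}
\label{COR}
Let $M$ be as in Theorem \ref{MAIN}.
\begin{itemize}
\item[1)] The homotopy fiber of $C(M)\to\hC(M)$ over the basepoint is $\Omega^{\infty+2}\Kinv(\bZ[\pi_{1}M])$.
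\item[2)] For every $i\geq 0$, an element of $\pi_{i+2}\Wh(M)$ has trivial cyclotomic trace if and only if it is the torsion of
an element of $\pi_{i}C(M)$ which becomes trivial in $\hC(M)$.
\item[3)] The group $\pi_{i}\hC(M)$ is uncountable for every odd $i$. In particular $C(M)\to \hC(M)$ is never an equivalence.
\end{itemize}
\end{corollary}

The closest earlier result is due to Krannich and Kupers \cite{KK}. They showed that the corresponding defect of
manifold calculus for diffeomorphisms, the Disc-structure space, is in high dimensions an infinite loop space which depends only on the
dimension and the tangential $2$-type, and that it is nontrivial for spin manifolds. They did not determine its homotopy type.
Corollary \ref{COR} answers this question for concordances. Theorem \ref{MAIN} is also an integral counterpart, for concordances
of arbitrary manifolds, of the rational pullback description of $B\mathrm{Top}(d)$ proposed by Randal-Williams \cite{RW}.
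As far as we know, a connection between manifold calculus and topological cyclic homology has been expected by several experts,
among them Krannich, Kupers and Mu\~noz-Ech\'aniz, and we make no claim to this idea. We do not treat
the full diffeomorphism group, or dimensions below $9$.

Most of the work goes into the following statement, in which no $K$-theory appears. Let $\Psi(X)$ be the fiber
of the map from the space of $h$-cobordisms on $X$ to the space of stable $h$-cobordisms.

\begin{theorem}
\label{MAIN2}
If $M$ is a compact smooth manifold of dimension $d\geq 9$, then the homotopy limit $\lim_{U\in\cD}\Psi(M_{U})$ is contractible.
\end{theorem}

To prove it we study $\Psi(X\times DV)$ as a functor of an inner product space $V$ with unit disc $DV$.
First we show that its suspension spectrum is the limit of its polynomial approximations in the sense of orthogonal calculus.
The reason is additivity: the first obstruction to this would be an additive invariant of bundles of manifolds,
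and the homotopy type of the cobordism category leaves no room for such an invariant.
Then we use the fact that the functor is acted on not only by linear isometries, but by families of them
parametrized by $X$. This forces each polynomial approximation to vanish in the limit over $\cD$.
The use of moduli spaces of handlebodies to study concordances goes back to Waldhausen \cite{Wald} and, unstably,
to Krannich \cite{Kr}.

\begin{nn} {\bf Organization of the paper.}
Section \ref{PRELIM} collects the constructions and theorems which we quote. In Section \ref{DISCS} we prove a disjunction
result for discs with free boundary. It is used in \S\ref{HANDLES} to show that the cobordism category can be replaced
by a subcategory of cobordisms with handles of index at most $3$. In \S\ref{TAME} we introduce tame functors and show that spaces of
embeddings of such cobordisms are tame, and in \S\ref{CONC} we deduce the same for spaces of concordances.
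Theorems \ref{MAIN2} and \ref{MAIN} and Corollary \ref{COR} are proved in Section \ref{PROOF}.
\end{nn}

\section{Preliminary constructions}
\label{PRELIM}

In this section we fix notation and state the results from the literature on which the proof depends.

\begin{nn}{\bf Conventions.}
\label{CONV}
Manifolds are smooth and compact, and corners are introduced or rounded as needed. The complement of a
submanifold of codimension $0$ means the closed complement. Topological categories are regarded as $\infty$-categories,
and $|\cC|$ is the classifying space of $\cC$. All limits, colimits, coends and fibers are homotopy ones. A spectrum is
\emph{$k$-connective} if its homotopy groups vanish in degrees $<k$.

Let $W$ be an $N$-manifold whose boundary is divided into two parts, $\partial W=A\cup F$. We write $\hd(W,A)\leq m$
if $W$ is obtained from a collar of $A$ by attaching handles of index $\leq m$, and we omit $A$ if it is empty. This implies that $(W,F)$ is
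$(N-m-1)$-connected, and for $m\geq 3$ the converse holds \cite[Theorem 3]{Wall}. If $m\geq 1$ and we remove one or more thickened parallel
copies of the cocore of every $m$-handle, then what remains has handle dimension $\leq m-1$.
We will also use the following consequence of the van Kampen and Hurewicz theorems: the connectivity of a pair $(Y,Y_{0})$
does not change under pushout along a $2$-connected map $Y_{0}\to Y_{0}'$.
\end{nn}

\begin{nn}{\bf Cubes.}
\label{CUBES}
An $r$-cube is a contravariant functor $E$ on the subsets of $\ur=\{1,\dots,r\}$. It is $k$-cartesian if
$E(\ur)\to\lim_{J\neq\ur}E(J)$ is $k$-connected, and $k$-cocartesian if $\colim_{J\neq\emptyset}E(J)\to E(\emptyset)$ is
$k$-connected. We use freely the rules for composites and fibers of cubes \cite[1.6, 1.8, 1.18]{Go2}.
By the \emph{$J$-face} of $E$ we mean its restriction to the subsets of a nonempty set $J$. The dual Blakers--Massey theorem
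\cite[Theorem 2.6]{Go2} says the following. If every $J$-face is $k(|J|)$-cartesian, where $k$ is nondecreasing, then $E$ is
$(r-1+\min\sum_{\alpha}k(|J_{\alpha}|))$-cocartesian, the minimum being taken over the partitions $\{J_\alpha\}$ of $\ur$.
We call $E$ a \emph{covering cube} if all its $J$-faces are $0$-cartesian. A covering cube is therefore $(r-1)$-cocartesian.
\end{nn}

\begin{theorem}[Multiple disjunction]
\label{DISJ}
Let $Y$ be an $n$-manifold, $n\geq 4$. Let $P, Q_{1},\dots,Q_{r}$ have handle dimensions at most $p,q_{1},\dots,q_{r}$ relative
to parts of their boundaries which are disjointly embedded in $\partial Y$ and kept fixed. Put $Q_{J}=\coprod_{i\in J}Q_{i}$ and
$\sigma=\sum_{i}(n-q_{i}-2)$.
\begin{itemize}
\item[(a)] If $r\geq 1$ and $Q_{\ur}\subset Y$, then $J\mapsto \Emb(P,Y\setminus Q_{J})$ is $(1-p+\sigma)$-cartesian.
\item[(b)] If $r\geq 2$, then $J\mapsto \Emb(Q_{J},Y)$ is $(3-n+\sigma)$-cartesian.
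\item[(c)] If $P\sqcup Q_{\ur}\subset Y$ and $p,q_{i}\leq n-3$, then the space $CE(P,Y)$ of concordance embeddings is connected, and
$J\mapsto CE(P,Y\setminus Q_{J})$ is $(n-p-2+\sigma)$-cartesian.
\end{itemize}
\end{theorem}

\noindent Parts (a) and (b) are Theorems A and B of Goodwillie and Klein \cite{GK}. Part (c) is due to Hudson and Goodwillie \cite{Go1};
see \cite[\S2]{GKK} for this formulation.

\begin{nn}{\bf Spaces of $h$-cobordisms.}
\label{HCOB}
Let $\cH(X)$ be the space of $h$-cobordisms on $X$, and let $\cH_{0}(X)=BC(X)$ be the component of the trivial one.
These are functors on the $\infty$-category of manifolds and embeddings of arbitrary codimension \cite{GIMM}. An embedding
$X\to X'$ with normal bundle $\nu$ sends an $h$-cobordism $H$ to the disc bundle over $H$ of the pullback of $\nu$,
extended trivially over the rest of $X'$. Put $\cH^{s}_{0}(X)=\colim_{q}\cH_{0}(X\times D^{q})$, so that
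$\Psi(X)=\fib(\cH_{0}(X)\to\cH^{s}_{0}(X))$. By \cite{WJR} the space $\cH^{s}_{0}(X)$ is equivalent to the basepoint component of
$\Omega^{\infty+1}\Wh(X)$, naturally for inclusions of codimension $0$; this defines $\tau$.
From Igusa's stability theorem \cite{Ig1} we need only the fact that $\Psi(X)$ is simply connected if $\dim X\geq 9$.
\end{nn}

\begin{nn}{\bf Manifold calculus.}
\label{MANCALC}
We will use two basic facts about the poset $\cD$. First, let $\Pi$ be a contravariant homotopy functor from finite complexes to spectra
which is \emph{polynomial of degree $\leq n$}, that is, takes strongly cocartesian $(n+1)$-cubes to cartesian ones. Then
\begin{equation}
\label{M1}
\colim_{U\in\cD}\Pi(M_{U})\simeq \Pi(\emptyset).
\end{equation}
Indeed, for every spectrum $E$ the cofunctor $U\mapsto\Map(\Pi(M\setminus U),E)$ on codimension $0$ submanifolds containing $\partial M$ is polynomial,
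so its value at $U=M$ agrees with its Taylor approximation \cite[\S\S5, 6, 10]{We2}. In particular $|\cD|$ is contractible.

Second, let $G$ be a contravariant functor from $\cD$ to spectra which inverts isotopy equivalences. Then for every $U_{0}\in\cD$
restriction is an equivalence
\begin{equation}
\label{M2}
\lim_{U\in\cD}G(U)\simeq\lim_{U>U_{0}}G(U).
\end{equation}
This is descent of Taylor approximations for complete Weiss covers (\cite[\S\S5, 10]{We2}, \cite[\S6]{KnK}). It applies
because for every finite set $S\subset M$ the elements $U>U_{0}$ which contain $S$ in their interior form a nonempty cofiltered poset.
\end{nn}

\begin{nn}{\bf Cobordism categories.}
\label{COB}
Let $\xi$ be a vector bundle of rank $N$ over a space $B$. A \emph{structure} on an $N$-manifold $W$ is a bundle map $TW\to\xi$, and a structure
on an $(N-1)$-manifold $P$ is a bundle map $TP\oplus\bR\to\xi$. A structured embedding is an embedding of codimension $0$ together with a path
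from the given structure to the induced one.

The objects of the category $\cC_{\xi}$ are structured $(N-1)$-manifolds,
possibly with boundary. The space of morphisms from $P$ to $Q$ is the moduli space of structured $N$-manifolds $W$ with
$\partial W=(P\sqcup Q)\cup F$, where everything is fixed on $P\sqcup Q$. We call $F$ the \emph{free boundary} of $W$.
The space $|\cC_{\xi}|$ is connected, and disjoint union makes it an infinite loop space. By a theorem of Genauer
\cite[Theorem 4.5]{Ge} the Pontryagin--Thom construction is an equivalence $\Omega|\cC_{\xi}|\simeq\Omega^{\infty}\Sus B$.
It is an infinite loop map, and it sends a bundle of morphisms $\emptyset\to\emptyset$ to its Becker--Gottlieb transfer (see \cite{RS}).
Thus the bundle of discs $D(\xi)$ exhibits $\Omega|\cC_{\xi}|$ as the free infinite loop space on $B$.

Let $\cJ$ be the topological category of finite dimensional inner product spaces and linear isometric embeddings. We write $|V|=\dim V$.
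Taking products with discs makes $V\mapsto\cC_{\xi\oplus V}$ a functor on $\cJ$. (To round corners associatively, equip $W$ with a
defining function $\rho$ of its free boundary, which is a convex choice, and replace $W\times DV$ by the subset of $W\times V$ on which
$\rho(x)-\|v\|^{2}\geq 0$.) These products preserve disjoint unions and discs. Therefore
\begin{equation}
\label{GEN}
|\cC_{\xi}|\longrightarrow|\cC_{\xi\oplus V}| \quad\text{is an equivalence for all }V.
\end{equation}
\end{nn}

\section{Disjoint discs}
\label{DISCS}

The goal of this section is to show that discs whose boundaries are free to move can be made coherently disjoint
far outside the range of general position. Throughout, $W$ is a manifold of dimension $N=j+m\geq 6$ with $\partial W=A\cup F$.
We assume that $m\geq 3$ and that $(W,F)$ is $(j-1)$-connected; equivalently, $\hd(W,A)\leq m$.

Let $j\geq 1$. By a \emph{handle of $A$} we mean a submanifold $D^{j-1}\times D^{m}\subset A$ which meets $\partial A$ in
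$\partial D^{j-1}\times D^{m}$. Fix a collar $\partial A\times I\subset F$. For a finite disjoint union $h$ of handles let
$CE(h,W)$ be the space of embeddings $h\times I\to W$ which are standard near $h\times 0\cup (h\cap\partial A)\times I$ and which meet
the rest of $\partial W$ transversely, in $F$ and exactly along $h\times 1$. The complement $W'$ of such an embedding $e$ has boundary
$(A\setminus h)\cup F'$. Up to homotopy $F$ is obtained from $F'$ by attaching $m$-cells, and $W=W'\cup_{F'}F$. So by \ref{CONV}
the pairs $(W',F')$ and $(W,F)$ have the same connectivity.

In particular $\hd(W',A\setminus h)\leq m$. Hence there is a
submanifold $Z\subset W$ of codimension $0$, disjoint from $F$ and from the image of $e$, such that $\hd(Z,Z\cap A)\leq m$ and such that
$W\setminus Z$ is a product $X\times I$ in which $e$ is the inclusion of $h\times I$. We call $Z$ a \emph{spine} for $e$.

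\begin{lemma}
\label{PAIR}
Let $h$ and $h'$ be disjoint. The space $CE(h,W)$ is nonempty, and for every $e'\in CE(h',W)$ every $e\in CE(h,W)$ is isotopic
to an embedding disjoint from $e'$.
\end{lemma}

\begin{proof}
The attaching spheres of handles of index $\leq m$ generically miss the discs $D^{j-1}\times 0$, so they can be moved off $h$.
This proves the first claim.

For the second it is enough to separate the cores $\Delta$ and $\Delta'$ of $e$ and $e'$, which are unions of
$j$-discs. If $j\leq 2$ this is general position, so let $j\geq 3$. Make $\Delta$ transverse to $\Delta'$, and let $Z$ be the union of a spine for $e'$
and a thin collar of $A$. Making the handles of $Z$ thin and transverse to $\Delta$, we arrange that $\Delta\cap Z$ consists of a collar
of $\Delta\cap A$ and finitely many small discs. Join these discs to the collar by disjoint arcs in $\Delta$. The arcs
can be chosen to miss $\Delta'$, which has codimension $m$.

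The complement of $Z\cup\Delta'$ is a product, so each arc, together with an arc in the frontier of $Z$, bounds
a $2$-disc in this complement. Since $N\geq 6$ and $m\geq 3$, we can choose these $2$-discs to be embedded, disjoint, and to meet $\Delta$ only in the original arcs.
Push $Z$ across them by an isotopy supported away from $\Delta'$. The complement of the new $Z$ is still a product $X\times I$
in which $\Delta'$ is vertical, and now $\Delta\cap Z$ is just a collar of $\Delta\cap A$ in $\Delta$. So the rest of $\Delta$ is a concordance
embedding of $\Delta\cap (X\times 0)$, of codimension $m$. By Theorem \ref{DISJ}(c) it is isotopic to the vertical one, which misses $\Delta'$.
\end{proof}

\begin{proposition}
\label{HALF}
If $h_{1},\dots,h_{r}$ are pairwise disjoint finite unions of handles of $A$, then $J\mapsto CE(h_{J},W)$ is a covering cube.
\end{proposition}

\begin{proof}
Every face is a cube of the same kind, so it suffices to show that the cube is $0$-cartesian. For $r=1$ this is Lemma \ref{PAIR}.
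Let $r\geq 2$ and $R=\{2,\dots,r\}$. Fix $e'\in CE(h_{R},W)$, and for $J\subset R$ let $W_{J}$ be the complement of $e'(h_{J}\times I)$.
Passing to fibers, we have to show that the cube $E(J)=CE(h_{1},W_{J})$ is $0$-cartesian.

Take $x\in\lim_{J\neq R}E(J)$. By Lemma \ref{PAIR} its image in $E(\emptyset)$ is isotopic to an embedding $e$ disjoint from $e'$.
Let $Z$ be a spine for $e\sqcup e'$, and put $E'(J)=CE(h_{1},W_{J}\setminus Z)$. Since $W\setminus Z$ is a product, $E'$ is a cube as in Theorem \ref{DISJ}(c),
and it is $r(m-2)$-cartesian.

Next consider the map $E'\to E$ on a $J$-face, as a cube of dimension $|J|+1$. Restriction to $h_{1}\times 1$
fibers $E'$ and $E$ over the same cube. The fibers form the cube of Theorem \ref{DISJ}(a) for embeddings of $h_{1}\times I$ in the complements of $Z$ and of the
$e'(h_{i}\times I)$, $i\in J$. So our cube is $k$-cartesian for
$$k=1-j+(N-m-2)+|J|(m-2)=|J|(m-2)-1\geq 0.$$
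The image of $x$ in $E(\emptyset)$ lifts up to homotopy to $E'(\emptyset)$ by the choice of $Z$. The last estimate says that a lift defined on the
proper subsets of $J$ extends to $J$. By induction on $|J|$ the point $x$ lifts to $\lim_{J\neq R}E'(J)$. It then lifts
to $E'(R)$, and hence to $E(R)$.
\end{proof}

Now let $j\geq 0$. A \emph{tube} is an embedding $D^{j}\times D^{m}\to W$ which meets $\partial W$ transversely, in the interior of $F$ and exactly along
$\partial D^{j}\times D^{m}$.

\begin{corollary}
\label{TUBES}
Let $r\geq 2$ and $a_{1},\dots,a_{r}\geq 0$. The cube which assigns to $J$ the space of disjoint tubes indexed by
$\coprod_{i\in J}\{1,\dots,a_{i}\}$ is $0$-cartesian.
\end{corollary}

\begin{proof}
For $j=0$ apply Theorem \ref{DISJ}(b). If $j\geq 1$, then up to isotopy equivalence a tube is the union of a half-ball resting on $F$ and of a piece
$h\times I$, where $h$ is a handle of the frontier of the half-ball. So the $i$-th group of tubes can be embedded in two stages, first the half-balls and then the remaining pieces.
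This divides our cube into $2^{r}$ cubes, and it suffices to show that each of them is $0$-cartesian.

If some direction of such a cube embeds half-balls, take fibers in that direction. We get a cube of spaces of framed points in $F$ which avoid submanifolds of
codimension $\geq 3$, and Theorem \ref{DISJ}(a) applies with $p=0$. In the one remaining cube all half-balls are already embedded.
Remove them from $W$ and add their frontiers to $A$. The pair $(W,F)$ stays $(j-1)$-connected, and Proposition \ref{HALF} applies.
\end{proof}

\section{Cobordisms with handles of small index}
\label{HANDLES}

Let $\xi$ have rank $N\geq 6$. For $j\geq -1$ let $\cS^{j}\subset\cC_{\xi}$ be the subcategory of those objects $P$ and morphisms $W$ for which
$(P,\partial P)$ and $(W,F)$ are $j$-connected. Put $\cS_{\xi}=\cS^{N-4}$. Its morphisms $W\colon P\to Q$ are those with $\hd(W,P\sqcup Q)\leq 3$.
In this section we prove the following

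\begin{theorem}
\label{SURGERY}
The inclusion $|\cS_{\xi}|\to|\cC_{\xi}|$ is an equivalence.
\end{theorem}

Up to the middle dimension, results of this kind are proved by the parametrized surgery of \cite{GMTW} and \cite{GRW}, which was carried over to
manifolds with boundary in \cite{BP}. Section \ref{DISCS} lets us go further.

For $0\leq j\leq N-4$ let $\cT^{j}$ be the category with
the objects of $\cS^{j-1}$ and with those morphisms $W\colon P\to Q$ for which $(W,F\cup Q)$ is $j$-connected. Then
$\cS^{j}\subset\cT^{j}\subset\cS^{j-1}$, and the first inclusion is full. Since $\cS^{-1}=\cC_{\xi}$, Theorem \ref{SURGERY} follows from the next two lemmas.

\begin{lemma}
\label{OBJ}
The inclusion $|\cS^{j}|\to|\cT^{j}|$ is an equivalence.
\end{lemma}

\begin{proof}
By Quillen's Theorem A it suffices to show that $\colim_{Q\in\cS^{j}}\cT^{j}(P,Q)$ is contractible for every object $P$ of $\cT^{j}$.
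We have $\hd(P)\leq m$, where $m=N-1-j\geq 3$. Let $h_{1},\dots,h_{r}$ be thickened parallel copies of the union of the cocores of the $m$-handles.
For $J\neq\emptyset$ the manifold $P_{J}=P\setminus h_{J}$ has handle dimension $\leq m-1$, so it is an object of $\cS^{j}$.

For $Q\in\cS^{j}$ let $G_{J}(Q)$ be the moduli space of morphisms $W\in\cT^{j}(P,Q)$ together with a point of $CE(h_{J},W)$. This is a cube of functors of $Q$.
Each such $(W,F)$ is $j$-connected, so Proposition \ref{HALF} applies to it (with $j+1$ in place of $j$). It shows that
$$\colim_{J\neq\emptyset}G_{J}(Q)\longrightarrow\cT^{j}(P,Q)$$
is $(r-1)$-connected. On the other hand, removing the image of $h_{J}\times I$ gives a natural equivalence $G_{J}(Q)\simeq\cS^{j}(P_{J},Q)$ for $J\neq\emptyset$.
Its inverse glues $h_{J}\times I$ back in, and the structure extends over this piece in a contractible space of ways.
The colimit of a corepresentable functor is contractible. So $\colim_{Q}\cT^{j}(P,Q)$ receives an $(r-1)$-connected map from a contractible space,
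for every $r$.
\end{proof}

\begin{lemma}
\label{MOR}
The inclusion $|\cT^{j}|\to|\cS^{j-1}|$ is an equivalence.
\end{lemma}

\begin{proof}
We use Theorem A again. Fix an object $Q$, and let $\cK$ be the comma category of the inclusion over $Q$. Its objects are the morphisms
$W\colon P\to Q$ of $\cS^{j-1}$. By isotopy extension a morphism from $W$ to $W'$ can be described as an embedding $W'\to W$ which preserves $Q$, the free boundary and the
structure, and whose complement (with an external collar of $P$ added) is a morphism of $\cT^{j}$. In this model the objects are topologized by their spaces of structures.
The full subcategory $\cK'$ of those $W$ which lie in $\cT^{j}$ has a terminal object. We have to show that $|\cK|$ is contractible.

Put $m=N-j$. Call a finite sequence of disjoint tubes in $W$ a \emph{complete system} if $(W,F\cup Q\cup\text{tubes})$ is $j$-connected. Complete systems exist:
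take the $j$-handles of a handle decomposition of $W$ relative to $F$ which has no handles of smaller index. A complete system in $W'$
remains complete under an embedding $W'\to W$ as above. Let $\cK_{J}$ be the category of objects of $\cK$ equipped with pairwise disjoint complete systems
indexed by $J\subset\ur$. For each $W$ the spaces of such data form a covering cube, by Corollary \ref{TUBES}. Taking the colimit over $W$ we see that
\begin{equation}
\label{AUG}
\colim_{J\neq\emptyset}|\cK_{J}|\longrightarrow|\cK|
\end{equation}
is $(r-1)$-connected. Since $r$ is arbitrary, it remains to show that this map is nullhomotopic.

Put $S=D^{j}\times S^{m-1}$; the pair $(S,\partial S)$ is $(j-1)$-connected. Given a tube in $W$ we form three cobordisms with target $Q$:
\begin{itemize}
\item $W^{0}=W$;
\item $W^{1/2}$ is the complement of $D^{j}\times\frac12D^{m}$, with the new boundary $S$ added to the source;
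\item $W^{1}$ is the complement of $D^{j}\times\frac14D^{m}$, with the new boundary added to the free boundary.
\end{itemize}
Let $F^{\epsilon}$ be the free boundary of $W^\epsilon$. By \ref{CONV} the pair $(W^{1},F^{1})$ has the connectivity of $(W,F\cup\text{tube})$, and
$(W^{1/2},F^{1/2})$ has the connectivity of $(W\setminus\text{point},F)$. The same holds with $Q$ added to the second term of each pair.
It follows that both operations preserve $\cK$ and $\cK'$, and that applying $W\mapsto W^{1}$ to all tubes of a complete system gives an object of $\cK'$.
The complements of $W^{1/2}$ in $W^{0}$ and in $W^{1}$ are $D^{N}$ and $S\times I$. These are $j$-connected relative to their whole boundaries,
so they are morphisms $\emptyset\to S$ of $\cT^{j}$. Thus we have natural morphisms $W^{0}\to W^{1/2}\leftarrow W^{1}$ in $\cK$.

Identify the realization of the poset $0\to\frac12\leftarrow 1$ with $[0,1]$. Applying these operations independently to each of the systems we get maps
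$\rho_{J}\colon[0,1]^{J}\times|\cK_{J}|\to|\cK|$. Setting a coordinate equal to $0$ amounts to forgetting the corresponding system, and
$\rho_{J}$ takes values in $|\cK'|$ where some coordinate equals $1$. The source of \eqref{AUG} is glued from the spaces $\Delta^{J}\times|\cK_{J}|$,
where $\Delta^{J}\subset[0,1]^{J}$ is the standard simplex. The formula
$$(t,u,x)\longmapsto\rho_{J}\bigl(tu/\textstyle\max_{i}u_{i},\,x\bigr)$$
defines a homotopy from \eqref{AUG} to a map into the contractible space $|\cK'|$.
\end{proof}

\section{Tame functors}
\label{TAME}

Our next goal is to control the way in which spaces of embeddings depend on the dimension. We use the orthogonal calculus of Weiss \cite{We1},
for functors $\Phi$ from $\cJ$ to spectra.

\begin{nn}{\bf Polynomial approximations.}
\label{ORTH}
The $n$-th approximation of $\Phi$ is $T_{n}\Phi=\colim_{i}\tau_{n}^{i}\Phi$. By \cite[2.2, 5.3]{We1} there are fiber sequences
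$$\Phi^{(n+1)}(V)\to\Phi(V)\to\tau_{n}\Phi(V),\qquad \Phi^{(m+1)}(V)\to\Phi^{(m)}(V)\to\Omega^{m}\Phi^{(m)}(V\oplus\bR),$$
where $\Phi^{(0)}=\Phi$. They show that $T_{n}$ preserves colimits. They also show that $\tau_{n}\Phi(V)$ is an iterated extension of the spectra
$\Omega^{m}\Phi^{(m)}(V\oplus\bR)$, $m\leq n$. Suppose that $\Phi(V)$ is $(q|V|+c)$-connective for all $V$. Then the same is true of $\Phi^{(m)}$ for $m\leq q$,
so for $n\leq q$ the operation $\tau_{n}$ improves the estimate by $q-n$. Hence $T_{n}\Phi\simeq 0$ for $n<q$, and $T_{q}\Phi(V)$ is $(q|V|+c)$-connective.

The layer $D_{n}\Phi=\fib(T_{n}\Phi\to T_{n-1}\Phi)$ is a colimit of shifts of the functor $V\mapsto S^{nV}$, which is homogeneous of degree $n$ \cite[\S\S5--7]{We1}.
So $D_{a}\Phi\wedge D_{b}\Gamma$ is homogeneous of degree $a+b$. Finally, if $T_{n}\Phi\simeq 0$ then $T_{n}(\Phi\wedge\Gamma)\simeq 0$ for every $\Gamma$.
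Indeed, on functors to spaces $T_{n}$ is a localization which preserves products, so internal mapping objects with polynomial targets are polynomial of the same degree.
This property passes to spectra, and the claim follows by adjunction.
\end{nn}

\begin{definition}
\label{TAMEDEF}
Put $R_{n}\Phi=\fib(\Phi\to T_{n-1}\Phi)$ and $R_{0}\Phi=\Phi$. Let $e\geq 1$. We say that $\Phi$ is \emph{$(n,e)$-tame} if $R_{m}\Phi(V)$ is
$m(|V|+e)$-connective for all $V$ and all $0\leq m\leq n$. It \emph{has slope $e$} if this holds for all $n$, and it is \emph{tame} if it has slope $1$.

If $\Phi$ takes values in spaces, let $\Phi(\infty)=\colim_{\cJ}\Phi=\colim_{q}\Phi(\bR^{q})$, and let $\Phi_{z}(V)$ be the fiber of $\Phi(V)\to\Phi(\infty)$ over $z$.
We apply the same terms to $\Phi$ if they apply to $\Sus\Phi_{z}$ for all $z$.
\end{definition}

A tame functor to spectra is the limit of its approximations $T_{n}\Phi$. The $(n,e)$-tame functors to spectra are closed under colimits and extensions, and by \ref{ORTH}
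they include all functors whose values are $n(|V|+e)$-connective. If $\Phi$ is $(n,e)$-tame and $m\leq n$, then $D_{m}\Phi=T_{m}R_{m}\Phi$ has $m(|V|+e)$-connective values.

\begin{lemma}
\label{PRODUCT}
Let $\Phi$ and $\Gamma$ be $(n-1,e)$-tame functors to spectra. Suppose that for some $V$ and some $k\leq n(|V|+e)$ the spectra $R_{n}\Phi(V)$ and $R_{n}\Gamma(V)$
are $k$-connective. Then so is $R_{n}(\Phi\wedge\Gamma)(V)$. If moreover $k<n(|V|+e)$ and all values of $\Phi$ and $\Gamma$ are $1$-connective, then it is $(k+1)$-connective.
In particular $(n,e)$-tame functors are closed under smash products.
\end{lemma}

\begin{proof}
Write $T=T_{n-1}$. The fiber $E$ of $\Phi\wedge\Gamma\to T\Phi\wedge T\Gamma$ is an extension of $T\Phi\wedge R_{n}\Gamma$ by $R_{n}\Phi\wedge\Gamma$.
So $TE\simeq 0$, and there is a fiber sequence
$$E\to R_{n}(\Phi\wedge\Gamma)\to R_{n}(T\Phi\wedge T\Gamma).$$
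The last term is an iterated extension of the functors $D_{a}\Phi\wedge D_{b}\Gamma$ with $a,b<n\leq a+b$, so its value at $V$ is $n(|V|+e)$-connective.
The functors $\Gamma$ and $T\Phi$ are $0$-connective, and they are $1$-connective under the additional hypothesis. This gives the required estimate for $E(V)$.
\end{proof}

For functors to spaces it follows that $(n,e)$-tameness is preserved by finite products. It is also preserved by colimits.
Indeed, if $\Phi$ maps to a constant functor then each fiber of this map is a colimit of functors $\Phi_{z}$, and fibers over a fixed base commute with colimits.

\begin{nn}{\bf Spaces of embeddings.}
\label{FAMILIES}
From now on $d\geq 9$ and $\xi$ has rank $N=d+1$. Let $X$ be a structured $d$-manifold, and let $W\colon P\to Q$ be a morphism of $\cS_{\xi}$.
By a \emph{family} $X_{\bullet}$ we mean one of the following functors on $\cJ$:
\begin{itemize}
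\item[(a)] $X_{V}=X\times DV$;
\item[(b)] $X_{V}=F_{V}:=F\times DV\cup W\times\partial DV$, the free boundary of $W\times DV$;
\item[(c)] $X_{V}=W\times DV$.
\end{itemize}
In each case $X_{V}$ has a structure with respect to $\xi\oplus V$, and $X_{V}\subset X_{V\oplus V'}$ has normal bundle $V'$, compatibly with the structures.
For a structured manifold $L$ of the same dimension as $X_{0}$ we get a functor $\Emb^{\xi}(L,X_{\bullet})$ on $\cJ$, whose value at $V$ is the
space of structured embeddings $L\times DV\to X_{V}$. In case (c) we assume that $\partial L$ contains $A=P\sqcup Q$, we keep everything fixed on $A\times DV$, and
we count handles relative to $A$.
\end{nn}

\begin{proposition}
\label{EMB}
Suppose that $L$ has handle dimension $\leq 2$ in cases {\rm (a)} and {\rm (b)}, or $\leq 3$ in case {\rm (c)}. Then $E=\Emb^{\xi}(L,X_{\bullet})$ is tame.
Moreover $E(\infty)$ is the space of maps $L\to X_{\infty}:=\colim X_{V}$ over $B$ (and under $A$), and $\pi_{0}E(V)\to\pi_{0}E(\infty)$ is a bijection for all $V$.
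\end{proposition}

\noindent Related estimates appear in \cite{We3} and \cite{ALV}.

\begin{proof}
Let $L$ have handle dimension $\leq p$. Put $e_{p}=d-3-2p$ in cases (a) and (b), and $e_{p}=d-1-2p$ in case (c). Then $e_{p}\geq d-7\geq 1$.
We show by induction on $p$ that $E$ has slope $e_{p}$.

\vskip .2cm
\noindent{\it One disc.} Let $L$ be a disc (together with a collar of $A$), lying over $b\in B$. In case (c) the functor $E$ is constant.
In cases (a) and (b) a structure amounts to a lift of the tangent bundle to the sphere bundle $S(\xi\oplus V)$, and $E(V)$ is the fiber of $X_{V}\to S(\xi\oplus V)$.
So there is a fiber sequence
$$E_{z}(V)\to Y(V)\to S(\xi_{b}\oplus V)=S^{d+V},$$
where $Y(V)$ is a fiber of $X_{V}\to X_{\infty}$. In case (a) the space $Y(V)$ is contractible. In case (b) it is the join of $\partial DV$ with a fiber of $F\to W$,
and that fiber is $(d-4)$-connected. In both cases $\Sus Y$ has slope $d-3$, and $E_{z}(V)$ is $(|V|+d-4)$-connected.
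The Wang sequence exhibits $\Sus E_{z}$ as an extension of $\Sus Y$ by $S^{d-1+V}\wedge\Sus E_{z}$. Applying it $n$ times we write $\Sus E_{z}$ as an iterated extension of
functors of slope $d-3$ and of a functor with $n(|V|+d-1)$-connective values. As $n$ is arbitrary, $E$ has slope $d-3$.

\vskip .2cm
\noindent{\it Several discs.} Let $p=0$ and $L=L'\sqcup D$, where $D$ is a disc. Up to equivalence $E$ is the open subspace of
$E'=\Emb^{\xi}(L',X_{\bullet})\times\Emb^{\xi}(D,X_{\bullet})$ where the center of $D$ is different from the centers of the discs $D'$ of $L'$. The complementary locus is
$$E''=\coprod_{D'}\Emb^{\xi}(L',X_{\bullet})\times\Emb^{\xi}(D,D'_{\bullet}),$$
and its normal bundle is trivialized as $\bR^{\dim L}\oplus V$ by the derivative of the embedding of $D'$. Taking fibers over $z\in E(\infty)=E'(\infty)$ we see that $\Sus E_{z}$ is
an extension of $\Sus E'_{z}$ by $S^{\dim L-1+V}\wedge\Sus\fib_{z}(E''\to E'(\infty))$. Lemma \ref{PRODUCT} and induction on the number of discs show that $E$ has slope $e_{0}$.

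\vskip .2cm
\noindent{\it Connectivity.} Let $p\geq 1$ and $\delta=\dim X_{V}$. By general position the map from $E(V)$ to the space of structured immersions is $(\delta-2p-1)$-connected.
By the Smale--Hirsch theorem the latter is the space of sections of a fibration over $L$ whose fibers are the spaces of embeddings of one disc.
By the first step it maps to the space of maps $L\to X_{\infty}$ over $B$ by an equivalence in case (c), and with $(|V|+d-4-p)$-connected fibers in the other cases.
This identifies $E(\infty)$, and shows that $E_{z}(V)$ is $a$-connected for $a=|V|+e_{p}$. The claim about $\pi_{0}$ follows.

\vskip .2cm
\noindent{\it The inductive step.} Fix $n\geq 1$ and put $r=2n$. Choose $r$ thickened parallel copies of the union of the cocores of the $p$-handles of $L$, and
let $L_{J}$ be obtained from $L$ by removing the copies whose indices are not in $J$. Then $L_{\ur}=L$, and $L_{J}$ has handle dimension $\leq p-1$ for $J\neq\ur$.
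Consider the cube $J\mapsto\Emb^{\xi}(L_{J},X_{\bullet})_{z}(V)$. Its edges are $a$-connected. A face of dimension $t\geq 2$ is $k$-cartesian for
$$k=3-\delta+t(\delta-p-2)=(\delta-2p-1)+(t-2)(\delta-p-2)\geq(t-1)a,$$
by Theorem \ref{DISJ}(b) and because the corresponding cubes of maps and of structures are cartesian. So every face of dimension $t\geq 1$ is $\lceil ta/2\rceil$-cartesian,
and by \ref{CUBES} the cube is $(r-1+na)$-cocartesian.

It follows that the fiber of
$$\Sus E_{z}\longrightarrow\lim_{J\neq\ur}\Sus\Emb^{\xi}(L_{J},X_{\bullet})_{z}$$
has $n(|V|+e_{p})$-connective values, and so it is unchanged by $R_{n}$. The limit lowers connectivity by less than $r=2n$. Therefore $R_{n}$ of the target has values which are
$(n(|V|+e_{p-1})-2n)$-connective, that is, $n(|V|+e_{p})$-connective. The same then holds for $R_{n}\Sus E_{z}$.
\end{proof}

\section{From embeddings to concordances}
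\label{CONC}

In this section we combine Theorem \ref{SURGERY} with Proposition \ref{EMB} to obtain the following

\begin{theorem}
\label{HTAME}
For every manifold $X$ of dimension $d\geq 9$ the functor $V\mapsto\cH_{0}(X\times DV)$ is tame.
\end{theorem}

We will need three lemmas. They show that the functor $V\mapsto|\cS_{\xi\oplus V}|$ is built by products and colimits out of spaces of embeddings and the functors
$\cH_{0}(L_{\bullet})$ with $\hd(L)\leq 2$.

\begin{lemma}
\label{DESTAB}
Let $p\leq 3$. Every structured $(d+|V|)$-manifold of handle dimension $\leq p$ is equivalent to $L\times DV$ for a structured $d$-manifold $L$ with $\hd(L)\leq p$.
The functor $\cS_{\xi}\to\cS_{\xi\oplus V}$ is essentially surjective, and surjective on the components of morphism spaces.
\end{lemma}

\begin{proof}
We proceed handle by handle. Suppose that a handle of index $i\leq 3$ is attached to $L\times DV$. The inclusion $\partial L\to\partial(L\times DV)$ is $(d-4)$-connected, so by general position
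the attaching sphere is isotopic into $\partial L$. Its framing comes from a framing in $\partial L$, since $\pi_{i-1}O(d-i)\to\pi_{i-1}O(d-i+|V|)$ is onto.
So the new manifold is again a product. Its structure reduces to $\xi$ by obstruction theory. The same argument, relative to $P\sqcup Q$, applies to morphisms.

An object of $\cS_{\xi\oplus V}$ has handle dimension $\leq 3$, so it has the form $P\times DV$ with $(P,\partial P)$ at least $2$-connected. The relative homology of $(P,\partial P)$ with local
coefficients is a shift of that of $(P\times DV,\partial)$, so $P$ is an object of $\cS_{\xi}$.
\end{proof}

\begin{lemma}
\label{KAN}
Let $X_{\bullet}$ be a family of type {\rm (a)} or {\rm (b)}. Then $\cH_{0}(X_{\bullet})$ is the realization of the bar construction with $s$-simplices
$$\coprod_{L^{0},\dots,L^{s}}\cH_{0}(L^{0}_{\bullet})\times\Emb^{\xi}(L^{0},L^{1}_{\bullet})\times\dots\times\Emb^{\xi}(L^{s-1},L^{s}_{\bullet})\times\Emb^{\xi}(L^{s},X_{\bullet}),$$
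where the $L^{i}$ range over structured $d$-manifolds of handle dimension $\leq 2$.
\end{lemma}

\begin{proof}
Fix $V$. In view of Lemma \ref{DESTAB} we have to show that for every structured $(d+|V|)$-manifold $Y$ the map $\colim_{L\to Y}\cH_{0}(L)\to\cH_{0}(Y)$ is an equivalence,
where $L$ ranges over the structured manifolds of that dimension with $\hd(L)\leq 2$. This is clear if $\hd(Y)\leq 2$.

Suppose that $\hd(Y)\leq m$, where $m\geq 3$.
Let $h_{1},\dots,h_{r}$ be thickened parallel copies of the union of the cocores of the $m$-handles, and put $Y_{J}=Y\setminus h_{J}$. The fiber of
$\cH_{0}(Y_{J})\to\cH_{0}(Y)$ is the connected space $CE(h_{J},Y\times I)$, so $J\mapsto\cH_{0}(Y_{J})$ is a covering cube by Proposition \ref{HALF}. For each $L$ the spaces of structured
embeddings $L\to Y_{J}$ form a covering cube as well, by Theorem \ref{DISJ}(a), since $1-2+|J|(m-2)\geq 0$. So both sides of our map take the cube $J\mapsto Y_{J}$ to an $(r-1)$-cocartesian cube.
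By induction on $m$ the map is an equivalence for $Y_{J}$ when $J\neq\emptyset$. As $r$ is arbitrary, it is an equivalence for $Y$.
\end{proof}

For a morphism $W\colon P\to Q$ of $\cS_{\xi}$ let $\cM_{W}(V)$ be the component of $W\times DV$ in the space of morphisms from $P\times DV$ to $Q\times DV$.

\begin{lemma}
\label{COMPONENT}
The functor $\cS_{\xi}\to\cS_{\xi\oplus V}$ is bijective on the components of morphism spaces. There is a fiber sequence of functors
$$\cH_{0}(F_{\bullet})\to\cM_{W}\to BG,$$
where $G\subset\Emb^{\xi}(W,W_{\bullet})$ is the union of the components of the structured diffeomorphisms of $W$.
\end{lemma}

\begin{proof}
Consider a structured diffeomorphism $W\times DV\to W'\times DV$ fixed on $A\times DV$. By Proposition \ref{EMB} it is isotopic, as a structured embedding,
to the product of $DV$ with an embedding $g\colon W\to W'$. The map $g$ is a simple homotopy equivalence, and $W$ and $W'$ have handles of index $\leq 3\leq N-3$. So the complement of $g$ is an
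$s$-cobordism on $F$, and $g$ is isotopic to a diffeomorphism. Together with Lemma \ref{DESTAB} this proves the first claim. It also shows that $G(V)$ consists of the components of
all structured diffeomorphisms of $W\times DV$. The sequence is now the delooping of the fibration which restricts a diffeomorphism to the complement of a collar of $F_{V}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HTAME}]
By Lemma \ref{KAN} (with $B=X$ and $\xi=TX\oplus\bR$) and Proposition \ref{EMB} it is enough to treat the functors $\cH_{0}(L_{\bullet})$, where $L$ is a $d$-manifold with $\hd(L)\leq 2$.
They are trivially $(0,1)$-tame. Let $n\geq 1$, and assume that they are all $(n-1,1)$-tame.

Fix $V$ and an integer $k$ with $-1\leq k<n(|V|+1)$. Let $\fT$ be the class of $(n-1,1)$-tame functors $\Phi$ to spaces for which all the spectra $R_{n}\Sus\Phi_{z}(V)$ are
$k$-connective. Assume that all $\cH_{0}(L_{\bullet})$ belong to $\fT$. This is true for $k=-1$, since $\Sus\Phi_{z}$ and $T_{n-1}\Sus\Phi_{z}$ are $0$-connective.
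We will show that $k$ can be raised by one, which completes the induction.

The class $\fT$ contains the tame functors and is closed under colimits. By Lemma \ref{PRODUCT} it is closed under finite products. For $\Phi\in\fT$ the spectrum $R_{n}\Sus\Phi(V)$ is $k$-connective, and we put
$$\omega(\Phi):=\pi_{k}R_{n}\Sus\Phi(V)=H_{0}\bigl(\Phi(\infty);\,\pi_{k}R_{n}\Sus\Phi_{z}(V)\bigr).$$
This group vanishes if $\Phi$ is tame. The functor $\omega$ takes disjoint unions to sums and realizations to coequalizers. If $\Phi,\Gamma\in\fT$ have connected values, then
\begin{equation}
\label{LEIBNIZ}
\omega(\Phi\times\Gamma)=\omega(\Phi)\oplus \omega(\Gamma).
\end{equation}
To see this, choose basepoints in $\Phi(0)$ and $\Gamma(0)$, split $\Sus(\Phi\times\Gamma)$, and apply Lemma \ref{PRODUCT} to the summand $\Sigma^{\infty}\Phi\wedge\Sigma^{\infty}\Gamma$.

Now let $B$ be any $d$-manifold with $\hd(B)\leq 2$. Put $\xi=TB\oplus\bR$ and $\Lambda=\omega(\cH_{0}(B_{\bullet}))$. We will show that $\Lambda=0$ by constructing
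an additive invariant with values in $\Lambda$.

\vskip .2cm
\noindent{\it Construction of the invariant.}
By Proposition \ref{EMB} every structured $d$-manifold $L$ with $\hd(L)\leq 2$ has a structured embedding in $B$, unique up to isotopy. It induces a homomorphism
$\omega(\cH_{0}(L_{\bullet}))\to\Lambda$. Let $X_{\bullet}$ be a family of type (a) or (b). Lemma \ref{KAN}, Proposition \ref{EMB} and \eqref{LEIBNIZ} show that $\cH_{0}(X_{\bullet})\in\fT$, and that
$\omega(\cH_{0}(X_{\bullet}))$ is the coequalizer of
$$\bigoplus_{L\to L'\to X_{0}}\omega(\cH_{0}(L_{\bullet}))\rightrightarrows\bigoplus_{L\to X_{0}}\omega(\cH_{0}(L_{\bullet})),$$
where the arrows in the indices are isotopy classes of structured embeddings. So we obtain a homomorphism $\lambda\colon \omega(\cH_{0}(X_{\bullet}))\to\Lambda$ which commutes with structured embeddings
of families.

Next let $W$ be a morphism of $\cS_{\xi}$. By Lemma \ref{COMPONENT} the functor $\cM_{W}$ is the realization of a simplicial object with $s$-simplices $G^{s}\times\cH_{0}(F_{\bullet})$, and $G$ is tame.
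Hence $\cM_{W}\in\fT$, and by \eqref{LEIBNIZ} the group $\omega(\cM_{W})$ is the group of coinvariants of $\omega(\cH_{0}(F_{\bullet}))$ under the structured diffeomorphisms of $W$. These act through
automorphisms of the family $F_{\bullet}$, so $\lambda$ descends to $\lambda\colon \omega(\cM_{W})\to\Lambda$. For $W=B\times I\colon\emptyset\to\emptyset$ this homomorphism is onto, since $F$ contains $B$.

\vskip .2cm
\noindent{\it Additivity.}
Let $\cN_{s}(V)$ be the space of $s$-simplices in the nerve of the topological category which has the discrete set of objects of $\cS_{\xi}$ and the morphism spaces of $\cS_{\xi\oplus V}$.
By Lemma \ref{COMPONENT} we have $\cN_{s}\in\fT$ and $\omega(\cN_{1})=\bigoplus_{W}\omega(\cM_{W})$, so we have an epimorphism $\lambda\colon \omega(\cN_{1})\to\Lambda$. We claim that it vanishes on the image of
$$\partial=d_{0}-d_{1}+d_{2}\colon \omega(\cN_{2})\to \omega(\cN_{1}).$$
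By \eqref{LEIBNIZ} the source is the sum of the groups $\omega(\cM_{W})\oplus \omega(\cM_{W'})$ over composable pairs $(W,W')$. On the summand $\omega(\cM_{W})$ one of the outer faces is the identity and
the other is zero. The face $d_{1}$ is induced by gluing on $W'$, and this is covered by the inclusion of the free boundary of $W\times DV$ in that of $(W\cup W')\times DV$.
So $d_{1}$ commutes with $\lambda$ on this summand. The other summand is treated in the same way, and the claim follows.

\vskip .2cm
\noindent{\it Conclusion.}
By Lemma \ref{DESTAB} the realization of $\cN_{\bullet}(V)$ is $|\cS_{\xi\oplus V}|$. By Theorem \ref{SURGERY} and \eqref{GEN} this is a constant functor of $V$.
Therefore the realization of the simplicial spectrum $R_{n}\Sus\cN_{\bullet}(V)$ is trivial. Its terms are $k$-connective, and the term of degree $0$ is trivial.
So $\pi_{k+1}$ of the realization is the cokernel of $\partial$. It follows that $\partial$ is onto, and hence that $\Lambda=0$.

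It remains to remove the coinvariants in the definition of $\omega$. Let $\Phi=\cH_{0}(B_{\bullet})$. As in Lemma \ref{DESTAB} the manifold $B$ is a product $B'\times I$, so stacking gives an action
$\Phi(0)\times\Phi\to\Phi$ which is unital up to homotopy. A loop in $\Phi(0)$ thus gives a self-homotopy of the identity of $\Phi$, and so its monodromy on the functor $\Phi_{z}$ is trivial.
Since $\pi_{1}\Phi(0)\to\pi_{1}\Phi(\infty)$ is onto (\ref{HCOB}), we get $\pi_{k}R_{n}\Sus\Phi_{z}(V)=\Lambda=0$, as required.
\end{proof}

\section{The unstable $h$-cobordism theorem}
\label{PROOF}

We are now ready to prove the theorems stated in the introduction. Both proofs use the same vanishing principle. Informally, it says that a functor of $M_{U}$ has trivial limit if it
is acted on by functions on $M_{U}$. All functors of $U$ below invert isotopy equivalences.

\begin{lemma}
\label{VANISH}
Let $G(Z,U)$ be a functor to spectra, contravariant in the finite complex $Z$ and in $U\in\cD$. Assume that for some $n$ all functors $G(-,U)$ are polynomial of degree $\leq n$, and that
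$G(\emptyset,U)\simeq 0$. Assume also that for $U_{0}<U$ the maps $G(\ast,U)\to G(M_{U_{0}},U)$ have retractions, natural in $U_{0}$ and $U$. Then $\lim_{U}G(\ast,U)\simeq 0$.
\end{lemma}

\begin{proof}
The functor $\Pi(Z)=\lim_{U}G(Z,U)$ is polynomial of degree $\leq n$, and $\Pi(\emptyset)\simeq 0$. By \eqref{M2} we may compute this limit over the elements $U>U_{0}$. So the constant functor
$\Pi(\ast)$ is a retract of the functor $U_{0}\mapsto \Pi(M_{U_{0}})$. Taking the colimit over $U_{0}$ and using \eqref{M1}, we find that $\Pi(\ast)$ is a retract of $\Pi(\emptyset)$.
\end{proof}

Let $\cG$ be the category whose objects are pairs $(U,V)\in\cD\times\cJ$. A morphism $(U,V)\to(U_{0},V')$ exists only if $U_{0}\leq U$, and is then a smooth map $g\colon M_{U}\to\cJ(V,V')$.
It determines an embedding
$$M_{U}\times DV\to M_{U_{0}}\times DV',\qquad (x,v)\mapsto(x,g(x)v).$$
The constant maps form a subcategory $\cD^{op}\times\cJ$ of $\cG$.

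\begin{proposition}
\label{GAUGE}
Let $\Phi$ be a functor from $\cG$ to spectra. Assume that for every $U$ the functor $\Phi(U,-)$ on $\cJ$ is the limit of its polynomial approximations, and that its colimit is trivial.
Then $\lim_{U}\Phi(U,0)\simeq 0$.
\end{proposition}

\begin{proof}
Since limits commute, it suffices to show that $\lim_{U}T_{n}\Phi(U,0)\simeq 0$ for each $n$. Define a functor of $V'\in\cJ$ by the coend
$$\Gamma(Z,U)(V')=\int^{V\in\cJ}\Map(Z,\cJ(V,V'))_{+}\wedge\Phi(U,V).$$
Then $\Gamma(\ast,U)=\Phi(U,-)$, while $\Gamma(\emptyset,U)$ is constant with value $\colim_{V}\Phi(U,V)\simeq 0$. If $U_{0}<U$, then maps defined on $M_{U_{0}}$ restrict to $M_{U}$ and so act on $\Phi(U,-)$.
This gives natural retractions $\Gamma(M_{U_{0}},U)\to\Gamma(\ast,U)$.

We apply Lemma \ref{VANISH} to $G(Z,U)=T_{n}\Gamma(Z,U)(0)$. It remains to check that $G$ is polynomial in $Z$. The functor $\Map(-,\cJ(V,V'))$ takes a strongly cocartesian $(n+1)$-cube of finite complexes
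to a strongly cartesian cube. The Stiefel manifold $\cJ(V,V')$ is $(|V'|-|V|-1)$-connected, so the edges of that cube are $(|V'|-c)$-connected, where $c$ does not depend on $V'$.
By \ref{CUBES} the total cofiber of its suspension spectrum is $(n+1)(|V'|-c)$-connective. By \ref{ORTH} this functor of $V'$ is annihilated by $T_{n}$. Since $T_{n}$ commutes with the coend,
$G(-,U)$ is polynomial of degree $\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN2}]
By \ref{HCOB} the assignment $(U,V)\mapsto\Psi(M_{U}\times DV)$ is a functor from $\cG$ to pointed simply connected spaces. For fixed $U$ it is the fiber of
$V\mapsto\cH_{0}(M_{U}\times DV)$ over the basepoint of its colimit. So its own colimit is contractible, and by Theorem \ref{HTAME} its suspension spectrum is tame.

A pointed simply connected space $Y$ is naturally the limit of its Goodwillie tower. The layers of this tower are
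$\Omega^{\infty}((\partial_{i}\wedge Y^{\wedge i})_{h\Sigma_{i}})$ for $i\geq 1$, where the $\partial_{i}$ are finite spectra \cite{Go3}. By Lemma \ref{PRODUCT} a suitable suspension of the functor
$$(U,V)\longmapsto\bigl(\partial_{i}\wedge\Psi(M_{U}\times DV)^{\wedge i}\bigr)_{h\Sigma_{i}}$$
is tame in $V$, so Proposition \ref{GAUGE} applies to it. Thus each layer of the Goodwillie tower of $\Psi(M_{U})$ has a contractible limit over $U$. By induction so does each stage of the tower,
and then so does $\Psi(M_{U})$.
\end{proof}

The stable part of Theorem \ref{MAIN} is contained in the following

\begin{proposition}
\label{TC}
We have $\lim_{U\in\cD}\Wh^{TC}(M_{U})\simeq 0$.
\end{proposition}

\begin{proof}
The topological Hochschild homology of $\bS[\Omega M_{U}]$ is the suspension spectrum $H(U)=\Sus\Map(S^{1},M_{U})$ of the free loop space. For $q\geq 1$ let $C_{q}\subset S^1$ be the cyclic group of order $q$, and put
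$$G(Z,U)=\bigl(\bS^{Z^{q}}\wedge H(U)\bigr)_{hC_{q}},$$
where $\bS^{Z^{q}}$ is the dual of $\Sus Z^{q}$ and $C_{q}$ permutes the factors. This is polynomial of degree $\leq q$ in $Z$ and trivial for $Z=\emptyset$. For $U_{0}<U$, evaluation of loops
at the points of $C_{q}$ gives an equivariant coaction $H(U)\to(M_{U_{0}}^{q})_{+}\wedge H(U)$, and hence natural retractions $G(M_{U_{0}},U)\to G(\ast,U)$.
By Lemma \ref{VANISH} we get $\lim_{U}H(U)_{hC_{q}}\simeq 0$.

For $q=1$ this says that $\lim_{U}H(U)\simeq 0$. So the limit also vanishes for the retract $\Sus M_{U}$ of $H(U)$, for all homotopy fixed point spectra of $H(U)$, and therefore
for the Tate spectra $H(U)^{tC_{p}}$. Finally, by \cite[Corollary 1.5 and \S II.4]{NS} there is a natural fiber sequence
$$TC(M_{U})\to H(U)^{hS^{1}}\to\prod_{p}\bigl(H(U)^{tC_{p}}\bigr)^{hS^{1}}.$$
Thus $\lim_{U}TC(M_{U})\simeq 0$, and the claim follows.
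\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Put $Y=\lim_{U}\cH_{0}(M_{U})$ and $Y^{s}=\lim_{U}\cH^{s}_{0}(M_{U})$. By isotopy extension and Theorem \ref{DISJ}(c) the space $CE(U,M)$ is the fiber of
$\cH_{0}(M_{U})\to\cH_{0}(M)$. So $\hC(M)$ is the fiber of $Y\to\cH_{0}(M)$. Define $\hC^{s}(M)$ to be the fiber of $Y^{s}\to\cH^{s}_{0}(M)$. We obtain a map of fiber sequences
$$\begin{CD}
C(M) @>>> \hC(M) @>>> Y\\
@V\tau VV @VVV @VVV\\
\Omega^{\infty+2}\Wh(M) @>>> \hC^{s}(M) @>>> Y^{s}.
\end{CD}$$
By Theorem \ref{MAIN2} the fiber of $Y\to Y^{s}$ over the basepoint is contractible. Hence $C(M)$ is also the fiber of $\hC(M)\to Y^{s}$, which means that the left square is cartesian.

It remains to identify its bottom map. By \ref{HCOB} we have
$$\hC^{s}(M)\simeq\Omega^{\infty+1}\lim_{U}\,\fib\bigl(\Wh(M_{U})\to\Wh(M)\bigr).$$
By the theorem of Dundas, Goodwillie and McCarthy \cite[Theorem 7.0.0.2]{DGM} the fiber of $\Wh(X)\to\Wh^{TC}(X)$ is $\Kinv(\bZ[\pi_{1}X])$ for connected $X$.
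The inclusion $M_{U}\to M$ is an isomorphism on fundamental groups, so in the last formula the trace allows us to replace $\Wh$ by $\Wh^{TC}$. Proposition \ref{TC} now gives
$\hC^{s}(M)\simeq\Omega^{\infty+2}\Wh^{TC}(M)$. By naturality of connecting maps, this equivalence identifies the bottom map of the square with the cyclotomic trace.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
Parts 1) and 2) follow by comparing the vertical fibers in Theorem \ref{MAIN}, using \cite{DGM} as above. For part 3) note that $\Kinv(\bZ[\pi_{1}M])$ has
$\Kinv(\bZ)\simeq\fib(A(\ast)\to TC(\ast))$ as a retract. In positive degrees $TC(\ast)$ agrees with its profinite completion, which is that of $\bS\vee\Sigma\mathbb{C}P^{\infty}_{-1}$
(\cite{BHM}, \cite[\S7.3]{DGM}). So its homotopy groups in positive odd degrees are uncountable. The homotopy groups of $A(\ast)$ and of $C(M)$ are countable.
It follows that the fiber of $C(M)\to\hC(M)$ has uncountable homotopy in every even degree, and then that $\hC(M)$ has uncountable homotopy in every odd degree.
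\end{proof}

\begin{thebibliography}{99}

\bibitem{ALV} G.~Arone, P.~Lambrechts, and I.~Voli\'c, \emph{Calculus of functors, operad formality, and rational homology of embedding spaces}, Acta Math. 199 (2007).

\bibitem{BD} B.~Badzioch and W.~Dorabia{\l}a, \emph{Additivity for the parametrized topological Euler characteristic and Reidemeister torsion}, arXiv:math/0506258.

\bibitem{BDKW} B.~Badzioch, W.~Dorabia{\l}a, J.~R. Klein, and B.~Williams, \emph{Equivalence of higher torsion invariants}, Adv. Math. 226 (2011).

\bibitem{BL} J.-M. Bismut and J.~Lott, \emph{Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. 8 (1995).

\bibitem{BHM} M.~B\"okstedt, W.~C. Hsiang, and I.~Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993).

\bibitem{BP} B.~Botvinnik and N.~Perlmutter, \emph{Stable moduli spaces of high-dimensional handlebodies}, J. Topol. 10 (2017).

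\bibitem{DGM} B.~I. Dundas, T.~G. Goodwillie, and R.~McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem{DWW} W.~Dwyer, M.~Weiss, and B.~Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003).

\bibitem{FM} J.~L. Fernandes and S.~Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.

\bibitem{GMTW} S.~Galatius, I.~Madsen, U.~Tillmann, and M.~Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009).

\bibitem{GRW} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).

\bibitem{Ge} J.~Genauer, \emph{Cobordism categories of manifolds with corners}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{Go1} T.~G. Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. 86 (1990), no.~431.

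\bibitem{Go2} T.~G. Goodwillie, \emph{Calculus II: analytic functors}, $K$-Theory 5 (1992).

\bibitem{Go3} T.~G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).

\bibitem{GIMM} T.~G. Goodwillie, K.~Igusa, C.~Malkiewich, and M.~Merling, \emph{On the functoriality of the space of equivariant smooth $h$-cobordisms}, arXiv:2303.14892.

\bibitem{GK} T.~G. Goodwillie and J.~R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem{GKK} T.~G. Goodwillie, M.~Krannich, and A.~Kupers, \emph{Stability of concordance embeddings}, arXiv:2207.13216.

\bibitem{Ig1} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988).

\bibitem{Ig2} K.~Igusa, \emph{Higher Franz--Reidemeister torsion}, AMS/IP Studies in Advanced Mathematics 31, 2002.

\bibitem{KnK} B.~Knudsen and A.~Kupers, \emph{Embedding calculus and smooth structures}, Geom. Topol. 28 (2024).

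\bibitem{Kr} M.~Krannich, \emph{A homological approach to pseudoisotopy theory. I}, Invent. Math. 227 (2022).

\bibitem{KK} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).

\bibitem{KRW} M.~Krannich and O.~Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, arXiv:2109.03500.

\bibitem{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem{RW} O.~Randal-Williams, \emph{Diffeomorphisms of discs}, Proceedings of the International Congress of Mathematicians, 2022.

\bibitem{RS} G.~Raptis and W.~Steimle, \emph{On the map of B\"okstedt--Madsen from the cobordism category to $A$-theory}, Algebr. Geom. Topol. 14 (2014).

\bibitem{Wald} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, Current trends in algebraic topology, Part 1, CMS Conf. Proc. 2, 1982.

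\bibitem{WJR} F.~Waldhausen, B.~Jahren, and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Studies 186, 2013.

\bibitem{Wall} C.~T.~C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).

\bibitem{We1} M.~Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. 347 (1995); erratum, ibid. 350 (1998).

\bibitem{We2} M.~Weiss, \emph{Embeddings from the point of view of immersion theory: Part I}, Geom. Topol. 3 (1999).

\bibitem{We3} M.~Weiss, \emph{Homology of spaces of smooth embeddings}, Q. J. Math. 55 (2004).

\end{thebibliography}

\end{document}
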